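\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\half}{\tfrac12}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\OS}{O_{\mathcal S}}
\newcommand{\OM}{O_{\mathcal M}}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}{\par\medskip$\bullet$\ }

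\title{On the Schr\"odinger-Newton equation and its solitons:\\ total condensation and total annihilation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A freely spreading solution of the three-dimensional Schr\"odinger-Newton (SN) equation is shown to be able to condense entirely into ground state solitons, leaving no radiation behind. Equivalently, a collision of these stable solitons can destroy every one of them. This happens whenever sufficiently many solitons of comparable masses and well-separated velocities meet, and a dilation-invariant coupling of the form $Gm^2/(\hbar v)$ exceeds a fixed threshold. The phases are arbitrary. The only selection rule on mass, momentum and energy turns out to be $E>|P|^2/(2M)$, and any distribution of velocities can be approximated.
\end{abstract}

\tableofcontents

\section{Introduction}

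The wave function of a particle of mass $m$, moving in the Newtonian field of its own probability density, obeys the Schr\"odinger-Newton (SN) equation
\begin{equation}
i\hbar\frac{\partial\psi}{\partial t}(t,x)=\left(-\frac{\hbar^2}{2m}\Delta-Gm^2\int_{\bR^3}\frac{|\psi(t,x')|^2}{|x-x'|}\,dx'\right)\psi(t,x).
\label{SNphys}
\end{equation}
Di\'osi \cite{Dio} and Penrose \cite{Pen} put it forward in connection with the idea that gravity localizes wave functions. Its geometry and its symmetry group, the SN group, are the subject of the work of Duval and Lazzarini \cite{DL}, which is our starting point. This group contains the Galilei transformations and the dilations, of dynamical exponent $5/3$, used in \cite{GG} to study the critical mass above which wave packets cease to spread.

The SN group produces a family of moving \emph{solitons} out of the ground state, and each of them is orbitally stable \cite{Lie,CL}. It also supplies the conserved charges. Symmetry does not tell us, however, whether gravity can carry a wave function from a state which spreads to a state which is localized. This is the question we take up, in its strongest form: can \emph{all} of a dispersing wave end up in solitons?

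Each of the two regimes is understood at one end of the time axis. Small localized data disperse, with a logarithmic phase correction \cite{HN,KP,PX}. Solutions tending to a sum of solitons in one time direction were constructed by Krieger, Martel and Rapha\"el \cite{KMR} for two bodies, and by Wu \cite{Wu} for any number. These constructions do not determine what happens at the other end. On the physical side, the growth and evaporation of solitons in a gas of waves have been studied by kinetic theory and numerics \cite{LPT,CSX}.

For related equations, two fast solitons are known to cross almost elastically \cite{AFS}, a collision may leave a small defect \cite{MM2}, and a small soliton may be split by a large one, as seen over a long finite time \cite{Per}. The theorem closest in spirit to ours is that of Jendrej and Lawrie \cite{JL}: an equivariant wave map which is a pure two-bubble in one time direction scatters in the other. It concerns a bubble and an anti-bubble, of opposite topological charges, in an energy-critical model.

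Our main results are (i) that a simultaneous collision of many SN solitons annihilates all of them above a critical coupling, whence total condensation by time reversal (Theorem \ref{main}), and (ii) the determination of the values of mass, momentum and energy at which this can occur (Corollary \ref{rule}). Both asymptotic states are exact, at $t=-\infty$ and at $t=+\infty$.

The mechanism is collective. A soliton crossed by another one at speed $v$ acquires a position-dependent phase of order $1/v$; this is the impulse approximation of stellar dynamics \cite{Spi}. We let $N$ solitons cross at once, at speeds of order $N$. Each encounter is then weak, while their sum is as large as we please. The difficulty is that the total mass diverges with $N$ and that the force has long range, so that all estimates have to be uniform in the number of solitons.

\medskip

Here is the plan. Section \ref{Compendium} gathers the definitions and states the theorem.

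Section \ref{Past} constructs the multi-soliton on a time interval independent of $N$.

In Section \ref{Collision} the collision is reduced to $N$ independent one-body problems.

Section \ref{Future} establishes a dispersion criterion for solutions of large mass, and completes the proof.

The selection rules are derived in Section \ref{Rules}, and Section \ref{Conclusion} lists what is left open. Some elementary inequalities are collected in the Appendix.

\section{Solitons and radiation: a compendium}\label{Compendium}

\subsection{Main definitions}

We put $\hbar=m=G=1$ and leave $\psi$ unnormalized, so that (\ref{SNphys}) becomes
\begin{equation}
i\partial_t\psi+\half\Delta\psi+V[\psi]\psi=0,
\qquad V[\psi]=K*|\psi|^2,\qquad K(x)=|x|^{-1}.
\label{SN}
\end{equation}
We write $\|\cdot\|$ for the $L^2$ norm, $\la u,u'\ra=\Re\int\bar uu'$, and $\la x\ra=(1+|x|^2)^{1/2}$.

By a \emph{solution} we mean a solution which is continuous in time with values in $\Sigma=\{u\in H^1: xu\in L^2\}$. The Cauchy problem is globally well-posed in $\Sigma$ and in $L^2$, and a bounded set of Schwartz data stays bounded in the Schwartz space over compact time intervals; see \cite{Caz} for this standard theory. The charges
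\[
M=\|\psi\|^2,\qquad P=\Im\int\bar\psi\nabla\psi,\qquad E=\half\|\nabla\psi\|^2-\half\int V[\psi]|\psi|^2
\]
are conserved. Time reversal acts by $\psi\mapsto\bar\psi(-t,x)$. At fixed $m$, the dilations act by $\psi\mapsto\lambda^2\psi(\lambda^2t,\lambda x)$; they multiply masses and velocities by $\lambda$, and energies by $\lambda^3$. In particular, any non-zero solution can be normalized by a dilation.

The generator of boosts, $J=x+it\nabla$, commutes with $i\partial_t+\half\Delta$. We set $\|u\|_J=\|u\|+\|Ju\|$. Since $|t|\,\big|\nabla|u|\big|\le|Ju|$, Hardy's inequality gives
\begin{equation}
\|K^2*|u|^2\|_\infty\le4\min\big(\|\nabla u\|^2,\,t^{-2}\|Ju\|^2\big),
\qquad
\|V[u]\|_\infty\le2|t|^{-1}\|u\|\,\|Ju\|.
\label{Hardy}
\end{equation}

For families of functions of $y\in\bR^3$, we write $u=\OS(\delta)$ if every Schwartz seminorm of $u$ is $O(\delta)$. We write $u=\OM(\delta)$ if $|\partial^\alpha u|\le C_\alpha\delta\la y\ra^{C_\alpha}$ for all $\alpha$.

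\step The \emph{ground state} $Q$ is the positive radial solution of unit mass of $-\half\Delta Q-V[Q]Q+\omega Q=0$, where $\omega>0$ \cite{Lie}. It is smooth and decays exponentially with its derivatives. The ground state of mass $m_j$ is $Q_j(y)=m_j^2Q(m_jy)$, with frequency $\omega_j=m_j^2\omega$ and energy $m_j^3E(Q)$. Put $Q_j^\sharp=2Q_j+y\cdot\nabla Q_j$, and
\[
\cL_j=-\half\Delta+\omega_j-\cP_j,\qquad \cP_ju=V[Q_j]u+2\big(K*\Re(Q_ju)\big)Q_j .
\]
The symmetries of the equation entail
\begin{equation}
\cL_j(iQ_j)=0,\quad\cL_j(\nabla Q_j)=0,\quad\cL_j(iyQ_j)=-i\nabla Q_j,\quad\cL_jQ_j^\sharp=-2\omega_jQ_j.
\label{kernel}
\end{equation}
We will use the following known coercivity property, which rests on the non-degeneracy of $Q$ \cite{Len}; see \cite{KMR} and \cite[Lemma 4.4]{Wu}. For $u\in H^1$,
\begin{equation}
\la u,\cL_ju\ra\ge c\|u\|_{H^1}^2-C\big(\la u,Q_j\ra^2+|\la u,yQ_j\ra|^2+\la u,iQ_j^\sharp\ra^2\big).
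\label{coer}
\end{equation}
By scaling, $c,C>0$ are uniform for $m_j$ in a compact subset of $(0,\infty)$.

\subsection{The two kinds of asymptotic states}

Let $x_1(t),\dots,x_N(t)$ solve Newton's equations, and let phases $\gamma_j(t)$ accompany them, according to
\begin{equation}
\ddot x_j=\nabla h_j(x_j),\qquad\dot\gamma_j=\half|\dot x_j|^2+\omega_j+h_j(x_j),\qquad h_j(x)=\sum_{k\ne j}\frac{m_k}{|x-x_k|}.
\label{Newton}
\end{equation}
The passage to the freely falling frame of the $j$-th body is implemented by
\[
(\cG_ju)(x)=e^{i(\dot x_j\cdot(x-x_j)+\gamma_j)}u(x-x_j).
\]
If $\ell_j$ denotes the first-order Taylor polynomial of $h_j$ at $x_j$, then
\begin{equation}
\big(i\partial_t+\half\Delta+\ell_j\big)\cG_j=\cG_j\big(i\partial_t+\half\Delta-\omega_j\big).
\label{frame}
\end{equation}

\step A solution is a \emph{pure $N$-soliton} at $\pm\infty$ if, for some solution of (\ref{Newton}) whose velocities $\dot x_j$ have distinct limits $v_j$,
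\[
\Big\|\psi(t)-\sum_j\cG_jQ_j\Big\|_{H^1}\longrightarrow0\qquad(t\to\pm\infty).
\]
Its charges are then
\begin{equation}
M=\sum m_j,\qquad P=\sum m_jv_j,\qquad E=\sum\big(\half m_j|v_j|^2+m_j^3E(Q)\big).
\label{charges}
\end{equation}

\step A solution is \emph{pure radiation} at $+\infty$ if $\|J\psi(t)\|=O(\log^4t)$ and if, for some $f\in L^2\cap L^4$,
\begin{equation}
\psi(t,x)=(it)^{-3/2}\exp\Big(\frac{i|x|^2}{2t}+iV[f]\big(\tfrac xt\big)\log t\Big)f\big(\tfrac xt\big)+o_{L^2}(1).
\label{radiation}
\end{equation}
Its velocity distribution is $|f|^2$. We have $\|\psi(t)\|_{L^6}=O(t^{-1}\log^4t)$, so that no soliton, however light, is present. Pure radiation at $-\infty$ is defined by time reversal.

\subsection{The annihilation theorem}

\begin{thm}\label{main}
For every $\beta\ge1$ there is $\Lambda_*=\Lambda_*(\beta)$, and for every $\kappa>0$ there is $N_0=N_0(\beta,\kappa)$, with the following property. Let $N\ge N_0$, and let masses $m_j$, offsets $b_j\in\bR^3$ and velocities $v_j\in\bR^3$ satisfy
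\begin{equation}
\beta^{-1}\le m_j\le\beta,\qquad|b_j|\le\beta,\qquad|v_j|\le N/\kappa,\qquad|v_j-v_k|\ge\kappa N^{2/3}\quad(j\ne k),
\label{H1}
\end{equation}
as well as
\begin{equation}
\boxed{\ \Lambda_j:=\sum_{k\ne j}\frac{m_k}{|v_j-v_k|}\ge\Lambda_*\qquad(j=1,\dots,N).\ }
\label{H2}
\end{equation}
Then the SN equation has a solution which is pure radiation at $+\infty$ and a pure $N$-soliton at $-\infty$, with masses $m_j$, velocities $\dot x_j(-\infty)=v_j$, positions $x_j(-1)=b_j-v_j$, and arbitrarily prescribed phases $\gamma_j(-1)$.

Its time reverse is pure radiation at $-\infty$ and a pure $N$-soliton at $+\infty$.
\end{thm}

As $\Lambda_*$ does not depend on $\kappa$, the hypotheses are compatible; explicit configurations are given in Section \ref{Rules}. They involve only inequalities, so that annihilation takes place on an open set of the $8N$ soliton parameters. The numbers $\Lambda_j$ are dilation-invariant. For a normalized solution of (\ref{SNphys}), they read
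\[
\Lambda_j=\frac{Gm^2}{\hbar}\sum_{k\ne j}\frac{p_k}{|v_j-v_k|},
\]
where $p_k$ is the probability carried by the $k$-th soliton. Condition (\ref{H2}) thus says that $m$ exceeds a critical mass.

From now on (\ref{H1}) is assumed and $N$ is large. Unless otherwise stated, implicit constants depend on $\beta$ and $\kappa$ only. We put $v_{jk}=v_j-v_k$, $a=\kappa N^{2/3}$ and $q_j=Q_j(\cdot-b_j)$. The boosts
\[
(\cB_ju)(x)=e^{i(v_j\cdot x-|v_j|^2t/2)}u(x-v_jt)
\]
commute with $J$ and with $i\partial_t+\half\Delta$.

\section{The incoming multi-soliton}\label{Past}

\begin{pro}\label{past}
There is $T_0=T_0(\beta,\kappa)$ such that, for large $N$, some pure $N$-soliton at $-\infty$ with the parameters of Theorem \ref{main} satisfies
\begin{equation}
\Big\|\psi-\sum_je^{i\alpha_j}\cB_jq_j\Big\|_J\lesssim N^{-1/2}\qquad\text{at }t=-T_0
\label{entrance}
\end{equation}
for some $\alpha_j\in\bR$. Moreover $\sup_t\|\nabla\psi(t)\|\lesssim N^{3/2}$.
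\end{pro}

The hypotheses being invariant under time reversal, we prove this at $+\infty$, with $x_j(1)=b_j+v_j$. The scheme, namely backward energy estimates followed by compactness, is that of \cite{MM1,KMR,Wu}. What has to be added is the uniformity in $N$.

In this section $t\ge1$, and $o(1)$ stands for $O(t^{-1/4}+N^{-1/4})$. A quantity is \emph{negligible} if it is $O((Nt)^{-n})$ for every $n$. Near the $j$-th body we write $y=x-x_j$.

\subsection{The approximate solution}

Put $x_j=v_jt+b_j+z_j$ with $z_j(1)=0$. By (\ref{sums}), the system $\dot z_j(t)=-\int_t^\infty\nabla h_j(x_j)$ defines a contraction of the set $\sup_{j,t}|\dot z_j|\le1$. Its solution satisfies
\begin{equation}
|\ddot x_j|\lesssim\frac1{Nt^2},\qquad|\dot z_j|\lesssim\frac1{Nt},\qquad|z_j|\lesssim\frac{\log t}N,\qquad d_{jk}:=|x_j-x_k|\ge\half|v_{jk}|t.
\label{traj}
\end{equation}
In particular (\ref{sums}) applies to the points $x_j/t$ as well.

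Let $R_j=\cG_jQ_j$ and $R=\sum R_j$. By (\ref{frame}),
\[
\cE:=\big(i\partial_t+\half\Delta+V[R]\big)R=\sum_j\tau_jR_j,\qquad\tau_j=V[R]-V[R_j]-\ell_j.
\]
On the ball $|y|\le at/8$, Newton's theorem and the exponential decay of $Q$ show that $\tau_j$ equals $h_j-\ell_j$ up to a term negligible in $C^1$. There, $h_j-\ell_j$ is harmonic, vanishes to second order at $y=0$, and has second derivatives $O(N^{-2}t^{-3}\log N)$. Outside this ball, $\tau_j$ and $\nabla\tau_j$ are polynomially bounded in $N$ and $|y|$, so their products with $R_j$ are negligible.

Write $\psi=R+\eps$. The SN equation becomes
\begin{equation}
i\partial_t\eps+\half\Delta\eps+\cP\eps=-F,
\label{eps}
\end{equation}
where
\[
\cP\eps=V[R]\eps+2(K*\Re\bar R\eps)R,\qquad F=\cE+V[\eps](R+\eps)+2(K*\Re\bar R\eps)\eps .
\]

\subsection{A comoving energy}

Fix a smooth, compactly supported $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$, with $-\half\le r\chi'(r)\le0$. We introduce a velocity field and a frequency field,
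\begin{align*}
A&=\frac xt-\sum_j\chi\Big(\frac{|x-x_j|}{\sqrt t}\Big)\Big(\frac xt-\dot x_j\Big),\\
\Omega&=1+\sum_j\chi\Big(\frac{|x-x_j|}{\sqrt N\,t}\Big)\big(\omega_j+h_j(x_j)-1\big).
\end{align*}
In each sum the supports are disjoint. On the ball $\cO_j=\{|y|\le\sqrt t\}$ we have $A=\dot x_j$ and $\Omega=\omega_j+h_j(x_j)=\omega_j+O(1/t)$. Everywhere, $c\le\Omega\le C$. We call $\cO^c$ the complement of $\bigcup\cO_j$.

By (\ref{traj}) we have $x/t-\dot x_j=y/t+O(t^{-1}\log2t)$ and $\frac d{dt}h_j(x_j)=O(t^{-2})$. Differentiation then yields
\begin{equation}
\begin{gathered}
|A-x/t|\lesssim t^{-1/2},\qquad|\nabla A|\lesssim t^{-1},\qquad|\nabla\Omega|\lesssim N^{-1/2}t^{-1},\\
|(\partial_t+A\cdot\nabla)A|+|(\partial_t+A\cdot\nabla)\Omega|+|\Delta\dv A|\lesssim t^{-3/2},
\end{gathered}
\label{Abounds}
\end{equation}
and, in the sense of quadratic forms,
\begin{equation}
\nabla A\le\Big(\frac32+o(1)\Big)\frac1t\,\mathbf 1_{\cO^c}.
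\label{threehalves}
\end{equation}

Define
\[
D=\nabla-iA,\qquad D_t=\partial_t+A\cdot\nabla+\half\dv A-i\big(\half|A|^2+\Omega\big),\qquad\cL=-\half D^2+\Omega-\cP,
\]
and $\|u\|_A^2=\|u\|^2+\|Du\|^2$. Equation (\ref{eps}) takes the form
\begin{equation}
D_t\eps=-i\cL\eps+iF.
\label{cov}
\end{equation}
Our energy is $\cH=\la\eps,\cL\eps\ra$.

Let $W=\sum_je^{-c|x-x_j|}$ with $c>0$ small. On $\cO_j$ we have $D_tR_j=i(\ddot x_j\cdot y)R_j$. Elsewhere, the additional terms involve only $\dv A$, $\Omega-\Omega(x_j)$ and $A-\dot x_j=O(|y|/t)$, and they gain a factor $e^{-c\sqrt t}$. Using (\ref{sums}) for the last bound, we get
\begin{equation}
|R|+|DR|\lesssim W,\qquad|D_tR|\lesssim t^{-2}W,\qquad W+(K+K^2)*W\lesssim1.
\label{W}
\end{equation}

\step \emph{The source.} We claim that, if $\|\eps\|_A\le1$,
\begin{equation}
\|\cE\|_A\lesssim N^{-3/2}t^{-3}\log N,\qquad\|F-\cE\|_A\lesssim\|\eps\|_A^2.
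\label{F}
\end{equation}
Up to negligible terms, $\cE$ is a sum of $N$ functions with disjoint supports and norms $O(N^{-2}t^{-3}\log N)$. This gives the first bound. For the second, use $\nabla(\bar uu')=\overline{Du}\,u'+\bar uDu'$. Cauchy-Schwarz and (\ref{W}) give $\|K*\Re\bar R\eps\|_{W^{1,\infty}}\lesssim\|\eps\|_A$. Hardy's inequality, with $\big|\nabla|\eps|\big|\le|D\eps|$, gives $\|V[\eps]\|_{W^{1,\infty}}\lesssim\|\eps\|_A^2$. The remaining term $V[\eps]R$ is estimated by Minkowski's inequality, $\|(K*g)W\|\lesssim\|g\|_{L^1}$, applied to $g=|\eps|^2$ and $g=\nabla|\eps|^2$.

\step \emph{The variation of the energy.} As $D_t-\partial_t$ is skew-symmetric, (\ref{cov}) implies
\[
\dot\cH=2\la\cL\eps,iF\ra+\la\eps,[D_t,\cL]\eps\ra.
\]
The contribution of $-\half D^2+\Omega$ to the last term is
\begin{multline*}
-\int\partial_\mu A_\nu\Re\big(\overline{D_\mu\eps}\,D_\nu\eps\big)
+\int\big(\nabla\Omega-(\partial_t+A\cdot\nabla)A\big)\cdot\Im(\bar\eps D\eps)\\
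+\int\big(\tfrac14\Delta\dv A+(\partial_t+A\cdot\nabla)\Omega\big)|\eps|^2 .
\end{multline*}
To treat $\cP$, write, with primes denoting evaluation at $x'$,
\begin{equation}
\la\eps,\cP\eps\ra=\iint K(x-x')\Big(|\eps|^2|R'|^2+2\Re(\bar R\eps)\Re(\bar R'\eps')\Big),
\label{Pform}
\end{equation}
and note that $\partial_t(\bar u_1u_2)+\dv(A\bar u_1u_2)=\overline{D_tu_1}\,u_2+\bar u_1D_tu_2$. Hence $\la\eps,[D_t,\cP]\eps\ra$ consists of two kinds of terms. In the first, one factor $R$ in (\ref{Pform}) is replaced by $D_tR$. These are $O(t^{-2})\|\eps\|^2$ by (\ref{W}) and (\ref{Schur}). In the second, $K$ is replaced by
\[
K_A(x,x')=(A(x)-A(x'))\cdot\nabla K(x-x').
\]
This kernel is $O(K/t)$ and vanishes on each $\cO_j\times\cO_j$. In $\int|K_A(x,x')|W(x')\,dx'$, the body nearest to $x$ therefore contributes $O(t^{-3/2})$, and all the others together $O(t^{-2})$. By (\ref{Schur}), this term is $O(t^{-3/2})\|\eps\|^2$. With (\ref{Abounds}) and (\ref{threehalves}) we arrive at
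\begin{equation}
\dot\cH\ge-\frac3{2t}\int_{\cO^c}|D\eps|^2-\frac{o(1)}t\|\eps\|_A^2-C\|\eps\|_A\|F\|_A .
\label{Hdot}
\end{equation}

\step \emph{Coercivity.} Let $\pi^1_j,\pi^2_j,\pi^3_j,\pi^4_j$ be the values of $\la\eps,\cG_j\xi\ra$ for
\[
\xi=Q_j,\qquad i\nabla Q_j,\qquad yQ_j,\qquad iQ_j^\sharp
\]
respectively. We denote by $|\pi^n|$ and $|\pi|$ the Euclidean norms of these families. They will be estimated by means of
\begin{equation}
\sum_j\Big(\int|g|\,e^{-c|x-x_j|}\Big)^2\lesssim\|g\|^2 .
\label{Bessel}
\end{equation}
Let $0\le\zeta_j\le1$ be supported in $\cO_j$, equal to $1$ for $|y|\le\sqrt t/2$, with $|\nabla\zeta_j|\lesssim t^{-1/2}$. Put $u_j=\cG_j^{-1}(\zeta_j\eps)$. As above, $V[R]-\sum\zeta_j^2V[R_j]$ and the integral of $K(x-x')\big(1-\sum\zeta_j(x)\zeta_j(x')\big)$ against $W(x')$ are uniformly $O(t^{-1/2})$. So (\ref{Schur}) gives
\[
\cH=\sum_j\la u_j,\cL_ju_j\ra+\int\Big(1-\sum_j\zeta_j^2\Big)\big(\half|D\eps|^2+\Omega|\eps|^2\big)+o(1)\|\eps\|_A^2 .
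\]
By (\ref{Bessel}), the numbers $\la u_j,\xi\ra$ differ from the $\pi_j^n$ by $o(1)\|\eps\|$ in $\ell^2$. We deduce from (\ref{coer}) that
\begin{equation}
\cH+C|\pi|^2+o(1)\|\eps\|_A^2\ \ge\ \max\Big(c\|\eps\|_A^2,\ \frac12\int_{\cO^c}|D\eps|^2\Big).
\label{Hcoer}
\end{equation}

\subsection{The symmetry modes}

From (\ref{frame}) and (\ref{eps}) we obtain
\[
\frac d{dt}\la\eps,\cG_j\xi\ra=\la\eps,\cG_j\cL_j(i\xi)\ra+\la i(F+g_j),\cG_j\xi\ra,
\]
where
\[
g_j=\tau_j\eps+2\!\!\sum_{(k,l)\ne(j,j)}\!\!(K*\Re\bar R_k\eps)R_l .
\]
By (\ref{kernel}), the first term on the right equals $0$, $0$, $-\pi^2_j$, $2\omega_j\pi^1_j$ for our four choices of $\xi$.

The contribution of $\cE$ is negligible. Indeed, $\la i(h_j-\ell_j)Q_j,\xi\ra$, computed on the ball $|y|\le at/8$, vanishes trivially for real $\xi$. It vanishes for the two other choices because $h_j-\ell_j$ contains only spherical harmonics of degree at least $2$.

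In $g_j$, the term $\tau_j\eps$ contributes $O(N^{-1}t^{-2})\|\eps\|$, and the terms with $l\ne j$ are negligible. As for $l=j$, we have on the same ball
\[
\sum_{k\ne j}K*\Re\bar R_k\eps=\sum_{k\ne j}\frac{\pi^1_k}{d_{jk}}+O\big(\la y\ra N^{-1}t^{-2}\|\eps\|\big).
\]
The constant term only affects $\pi^4_j$, and the matrix $(1/d_{jk})$ is bounded on $\ell^2$ by (\ref{sums}). Summing the squares over $j$, and using (\ref{F}) and (\ref{Bessel}) for $F-\cE$, we find
\begin{equation}
|\dot\pi^1|+|\dot\pi^2|\lesssim\mathsf e,\qquad|\dot\pi^3|+|\dot\pi^4|\lesssim|\pi^1|+|\pi^2|+\mathsf e,
\label{modes}
\end{equation}
where $\mathsf e=N^{-1/2}t^{-2}\|\eps\|+\|\eps\|_A^2+(Nt)^{-4}$.

\subsection{Proof of Proposition \ref{past}}

For $T>T_0$, let $\psi_T$ be the (Schwartz) solution with $\psi_T(T)=R(T)$. Suppose that
\begin{equation}
\|\eps(t)\|_A\le N^{-1}t^{-2}
\label{boot}
\end{equation}
on some interval $[t_*,T]$ with $t_*\ge T_0$. Then $\mathsf e\lesssim N^{-3/2}t^{-4}$, and two integrations of (\ref{modes}) from $T$ give $|\pi|\lesssim N^{-3/2}t^{-2}$. By (\ref{F}), $\|F\|_A=o(1)N^{-1}t^{-3}$. Now (\ref{Hdot}) and (\ref{Hcoer}) yield
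\[
\frac d{dt}(t^3\cH)\ge-o(1)N^{-2}t^{-2}.
\]
Since $\cH(T)=0$, we get $\cH\le o(1)N^{-2}t^{-4}$, and then $\|\eps\|_A^2\le o(1)N^{-2}t^{-4}$ by (\ref{Hcoer}). For $T_0$ and $N$ large this improves (\ref{boot}), which therefore holds on all of $[T_0,T]$.

Fix $N$ and let $T\to\infty$. The conservation laws bound $\psi_T$ in $H^1$, and $\|J\eps\|\lesssim t\|\eps\|_A$ by (\ref{Abounds}). Thus $\psi_T(T_0)$ is bounded in $\Sigma$, and a subsequence converges in $L^2$ and weakly in $\Sigma$. The solution $\psi$ issued from the limit satisfies (\ref{boot}) for all $t\ge T_0$, and $E(\psi)\le\lim E(R(T))$. Since $R$ is bounded in $H^2$, while $\eps$ is bounded in $H^1$ and tends to $0$ in $L^2$, we also have $E(\psi)-E(R(t))-\half\|\nabla\eps(t)\|^2\to0$. It follows that $\eps\to0$ in $H^1$, so $\psi$ is a pure $N$-soliton.

By (\ref{charges}), $M^3+|E|\lesssim N^3$. As $\int V[\psi]|\psi|^2\le2M^{3/2}\|\nabla\psi\|$, the bound on $\nabla\psi$ follows. Finally, (\ref{traj}) gives $R_j=e^{i\alpha_j}\cB_j\big(q_j+\OS(N^{-1})\big)$ at time $T_0$. With (\ref{orth}) and (\ref{boot}), this proves (\ref{entrance}). \qed

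\section{The collision}\label{Collision}

\subsection{The gravitational kick}

In the frame of the $j$-th soliton, and as long as they keep their shape, the other ones create the potential
\[
U_j(t,y)=\sum_{k\ne j}V[q_k](y+v_{jk}t).
\]
All derivatives of $V[q_k]$ of order at least $1$ are $O(\la x\ra^{-2})$. So (\ref{sumst}) and the inequality $\la y+z\ra^{-1}\lesssim\la y\ra\la z\ra^{-1}$ give
\begin{equation}
U_j(t,y)-U_j(t,0)=\OM\big(N\la Nt\ra^{-2}\big).
\label{U}
\end{equation}
This is a pulse of height $N$ and duration $1/N$. We define the \emph{kick}
\begin{equation}
\boxed{\ \Theta_j(y)=\int_{-\infty}^\infty\big(U_j(t,y)-U_j(t,0)\big)\,dt\ }
\label{kick}
\end{equation}
which is $\OM(1)$. For $t>0$, let $\phi_j$ be the solution of (\ref{SN}) with initial value $e^{i\Theta_j}q_j$. For $t<0$, put $\phi_j=e^{i\omega_jt}q_j$.

\begin{pro}\label{collision}
Let $\psi$ be as in Proposition \ref{past}, and let $T_1\ge1$. For $N$ large there are $\theta_j\in\bR$ such that
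\[
\Big\|\psi-\sum_je^{i\theta_j}\cB_j\phi_j\Big\|_J\le C(\beta,\kappa,T_1)\,N^{-1/2}\log N\qquad\text{at }t=T_1 .
\]
\end{pro}

The error is small in absolute terms, although $\|\psi\|$ is of order $\sqrt N$. In the proof, $t$ ranges over $I=[-T_0,T_1]$, and constants may depend on $T_1$.

\subsection{The approximate solution}

Set $\varphi_j=e^{i\vartheta_j}\phi_j$, where
\[
\vartheta_j(t,y)=\int_{-\infty}^t\big(U_j(s,y)-U_j(s,0)\big)ds-\mathbf 1_{t>0}\,\Theta_j(y)=\OM\big(\la Nt\ra^{-1}\big).
\]
Then $\varphi_j$ is continuous across $t=0$, and $\varphi_j=\OS(1)$. At both ends of $I$ we have $\varphi_j-\phi_j=\OS(N^{-1})$.

The function $|\varphi_k|^2-q_k^2=|\phi_k|^2-q_k^2$ is $\OS(|t|)$ and has zero integral. Hence $V[\varphi_k]-V[q_k]$ and its derivatives are $O(|t|\la x\ra^{-2})$. Evaluated at $y+v_{jk}t$ and summed over $k\ne j$, these differences are $\OM(|t|N\la Nt\ra^{-2})=\OM(\la Nt\ra^{-1})$. With $V_d=\sum_kV[\cB_k\varphi_k]$, we therefore have
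\begin{equation}
\big(i\partial_t+\half\Delta+V_d-U_j(t,0)\big)\cB_j\varphi_j=\cB_jr_j,\qquad r_j=\OS\big(\la Nt\ra^{-1}\big).
\label{rj}
\end{equation}

We now redefine
\[
R=\sum_je^{i\theta_j(t)}\cB_j\varphi_j,\qquad\eps=\psi-R,\qquad Z=V[\psi]-V[R].
\]
A direct Gronwall argument would lose a power of $N$, because $\int_I\|V[R]\|_\infty\,dt$ is of order $\log N$. We avoid this loss by letting the phases absorb the nearly constant part of $Z$. If $Z_j$ denotes the mean of $Z$ over the unit ball centred at $v_jt$, we require
\begin{equation}
\dot\theta_j=U_j(t,0)+Z_j .
\label{phases}
\end{equation}
The right-hand side is continuous in $t$, and smooth and periodic in $(\theta_k)$, so this system is solvable on $I$. By (\ref{entrance}) and (\ref{orth}), the initial phases can be chosen so that $\|\eps(-T_0)\|_J\lesssim N^{-1/2}$. We obtain
\begin{equation}
\big(i\partial_t+\half\Delta+V[\psi]\big)\eps=-\sum_je^{i\theta_j}\cB_jr_j-V_cR-S,
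\label{eps2}
\end{equation}
where
\[
V_c=V[R]-V_d,\qquad S=\sum_je^{i\theta_j}(Z-Z_j)\cB_j\varphi_j .
\]

\step \emph{Interference.} We have $V_c=K*\rho_c$, where $\rho_c$ is a sum over $j\ne k$ of terms $e^{iv_{jk}\cdot x}g_{jk}(x-v_jt)$, with $g_{jk}=\OS(\la v_{jk}t\ra^{-4})$. The Fourier transform of $K$ is $O(|p|^{-2})$, and those of $\nabla K$ and $K^2$ are $O(|p|^{-1})$. Consequently,
\[
\|V_c\|_\infty+|t|\,\|\nabla V_c\|_\infty+|t|\,\|K^2*\rho_c\|_\infty\lesssim\eta(t):=\sum_{j\ne k}|v_{jk}|^{-2}\la v_{jk}t\ra^{-3}.
\]
By (\ref{sums}), $\eta\lesssim1$ and $\int\eta\,dt\lesssim N^{-1}\log N$. Since $\|R\|_J\lesssim\sqrt N$ by (\ref{orth}), and $[J,V_c]=it\nabla V_c$, we conclude from (\ref{rj}) and (\ref{orth}) that
\begin{equation}
\int_I\Big(\Big\|\sum_je^{i\theta_j}\cB_jr_j\Big\|_J+\|V_cR\|_J\Big)dt\lesssim N^{-1/2}\log N .
\label{source}
\end{equation}
Estimating the diagonal terms by (\ref{sumst}), we also get
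\begin{equation}
\|V[R]\|_\infty+\|K^2*|R|^2\|_\infty+\|R\|_\infty\lesssim|t|^{-1}.
\label{Rbounds}
\end{equation}

\subsection{Proof of Proposition \ref{collision}}

We argue on the largest interval starting at $-T_0$ on which $\|\eps\|_J\le N^{-1/4}$.

\step We have $Z=K*\sigma$ with $\sigma=\Re\big(\overline{(2R+\eps)}\,\eps\big)$. So (\ref{Schur}), (\ref{Rbounds}) and (\ref{Hardy}) give
\[
\|\nabla Z\|^2=4\pi\int\sigma\,K*\sigma\lesssim\|V[2R+\eps]\|_\infty\|\eps\|^2\lesssim|t|^{-1}\|\eps\|^2 .
\]
If $u_j=\OS(1)$, then (\ref{orth}), (\ref{Poincare}) and (\ref{sumst}) give
\[
\Big\|\sum_j(Z-Z_j)\cB_ju_j\Big\|^2\lesssim\sum_j\int|\nabla Z|^2\la x-v_jt\ra^{-4}\lesssim\big(1+N\la Nt\ra^{-3}\big)\|\nabla Z\|^2 .
\]
This applies to $S$ and to $JS-it(\nabla Z)R$, while $\|t(\nabla Z)R\|\lesssim\|\nabla Z\|$ by (\ref{Rbounds}). Therefore
\begin{equation}
\|S\|_J\lesssim|t|^{-1/2}\big(1+N^{1/2}\la Nt\ra^{-3/2}\big)\|\eps\| .
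\label{S}
\end{equation}
The integral over $I$ of the coefficient of $\|\eps\|$ is bounded independently of $N$.

\step Applying $J$ to (\ref{eps2}) produces the further term $it(\nabla V[\psi])\eps$. We have $\|\nabla\eps\|\le\|\nabla\psi\|+\|\nabla R\|\lesssim N^{3/2}$. Hence (\ref{Rbounds}) and (\ref{Hardy}) give
\begin{equation}
|t|\,\|\nabla V[\psi]\|_\infty\lesssim1+\min\big(N^3|t|,\,N^{-1/2}|t|^{-1}\big),
\label{force}
\end{equation}
whose integral over $I$ is bounded as well.

\step The operator on the left of (\ref{eps2}) generates a unitary evolution. By (\ref{source}), (\ref{S}), (\ref{force}) and Gronwall's lemma, $\|\eps\|_J\lesssim N^{-1/2}\log N$. For large $N$ our interval is thus the whole of $I$. By (\ref{orth}), replacing $\varphi_j(T_1)$ with $\phi_j(T_1)$ costs $O(N^{-1/2})$. \qed

\section{Dispersion of the debris}\label{Future}

\subsection{A projective intermezzo}

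The inversion of time belongs to the SN group in four space dimensions only \cite{DL}. In three dimensions it is still a useful change of variables. For $t\ge1$, define the \emph{profile} $w$ of $\psi$ by
\[
\psi(t,x)=(it)^{-3/2}e^{i|x|^2/2t}\,w(t,x/t).
\]
This unitary map turns $J$ into $i\nabla$, and $\cB_j$ into the translation by $v_j$. The SN equation becomes
\begin{equation}
\boxed{\ i\partial_tw+\frac1{2t^2}\Delta w+\frac1tV[w]\,w=0 .\ }
\label{profile}
\end{equation}
As in the small data theory \cite{HN,KP,PX}, we will play the slow growth of the derivatives of $w$ against the freezing of $|w|^2$. Since our solutions have large mass, we do this in the uniformly local norm
\[
\|\rho\|_\ul=\sup_{z\in\bR^3}\big\|\la y-z\ra^{-2}\rho\big\|_{L^1\cap L^2}.
\]
We also put $\|u\|_X=\|u\|_{H^2}+\||y|^2u\|$, a norm which controls $\|\la y\ra u\|_{H^1}$. In this subsection and the next one, constants are absolute unless otherwise stated.

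\begin{lem}\label{linear}
Let $w$ be the profile of a solution, and suppose that $\||w|^2\|_\ul\le B$ on $[T,T']$, where $B,T\ge1$. Put $L(t)=B(1+\log(t/T))$. Then the solutions of the linear equation $i\partial_tu+\frac1{2t^2}\Delta u+\frac1tV[w]u=0$ satisfy, on $[T,T']$,
\[
\|u(t)\|_{H^1}\lesssim L(t)^2\|u(T)\|_{H^1},\qquad\|u(t)\|_X\lesssim L(t)^4\|u(T)\|_X .
\]
The same holds with $X$ centred at any point of $\bR^3$.
\end{lem}

\begin{proof}
Since $w\in H^1$, multiplication by $V=V[w]$ is bounded on $H^1$ and on $X$, so these spaces are preserved. On each unit cube, $\|\nabla V\|_{L^6}+\|\Delta V\|_{L^2}\lesssim B$: use the Hardy-Littlewood-Sobolev inequality for the nearby mass, and the $L^1$ part of the norm for the rest. The Gagliardo-Nirenberg inequalities, summed over the cubes, then give
\[
\|u\nabla V\|\lesssim B\|u\|^{1/2}\|u\|_{H^1}^{1/2},\qquad\|[\Delta,V]u\|\lesssim B\|u\|^{1/4}\|u\|_{H^2}^{3/4}.
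\]
Hence $t\frac d{dt}\|u\|_{H^s}^{1/(2s)}\lesssim B\|u\|^{1/(2s)}$ for $s=1,2$. As $\|u\|$ is constant, the Sobolev bounds follow. Finally $\frac d{dt}\||y|^2u\|\lesssim t^{-2}\|u\|_X$, and Gronwall's lemma concludes. The last assertion holds because the hypothesis is translation-invariant.
\end{proof}

\subsection{A criterion for pure radiation}

\begin{pro}\label{criterion}
There is an absolute constant $C_0\ge1$ with the following property. Let $\Gamma\ge1$ and $T\ge C_0\Gamma^{C_0}$. Suppose that the profile of a solution $\psi$ decomposes as
\[
w(T)=w_0+\sum_{j=1}^nw_j(\cdot-v_j),
\]
for some $n\ge0$ and some points $v_j$, with
\[
\|w_0\|_{H^1}\le\Gamma,\qquad\|w_j\|_X\le\Gamma\quad(j\ge1),\qquad\sup_z\sum_j\la z-v_j\ra^{-1}\le\Gamma .
\]
Then $\||w(t)|^2\|_\ul\le C_0\Gamma^4$ for all $t\ge T$, and $\psi$ is pure radiation at $+\infty$.
\end{pro}

\begin{proof}
Let each summand evolve by the linear equation of Lemma \ref{linear}, so that the decomposition persists. Since $\la y-z\ra^{-1}\lesssim\la y-v_j\ra\la z-v_j\ra^{-1}$, we have
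\[
[w]:=\sup_z\|\la y-z\ra^{-1}w\|_{H^1}\lesssim\|w_0\|_{H^1}+\Gamma\max_{j\ge1}\|w_j\|_X .
\]
Moreover $\||w|^2\|_\ul\lesssim[w]^2$. We can thus pick $B=C\Gamma^4$ such that $\||w(T)|^2\|_\ul\le B/3$. As long as $\||w|^2\|_\ul\le B$, the lemma gives $[w]\lesssim\Gamma^2L^4$.

\step Fix $z$ and put $\sigma=\la y-z\ra^{-2}|w|^2$. Then $\|\nabla\sigma\|_{L^1}+\|\sigma\|_{L^3}\lesssim[w]^2$. The continuity equation
\begin{equation}
\partial_t|w|^2=-t^{-2}\dv\Im(\bar w\nabla w)
\label{continuity}
\end{equation}
shows that $\partial_t\sigma=t^{-2}(\dv g_1+g_0)$, with $\|g_0\|_{L^1}+\|g_1\|_{L^1}\lesssim[w]^2$. Mollifying $\sigma$ at the scale $t^{-1/2}$, we get $\|\sigma(t')-\sigma(t)\|_{L^1}\lesssim t^{-1/2}\sup_{[t,t']}[w]^2$ for $t\le t'\le2t$. Interpolation with $L^3$ yields
\begin{equation}
\big\||w(t')|^2-|w(t)|^2\big\|_\ul\lesssim t^{-1/8}\sup_{[t,t']}[w]^2 .
\label{freeze}
\end{equation}
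Summing over dyadic intervals, we obtain $\||w(t)|^2-|w(T)|^2\|_\ul\lesssim T^{-1/8}\Gamma^4B^8$. This is at most $B/3$ if $C_0$ is large enough. By continuity, $\||w|^2\|_\ul\le B$ for all $t\ge T$.

\step From here on, constants may depend on $\psi$. By the lemma, $\|w\|_{H^1}\lesssim\log^2t$ for large $t$, which bounds $J\psi$. The proof of (\ref{freeze}), without the weight, shows that $|w|^2$ converges in $L^1\cap L^2$ to some $\rho_\infty$, at the rate $t^{-1/9}$. So $V[w]$ converges uniformly to $V_\infty=K*\rho_\infty$ at the same rate.

As $\nabla V_\infty\in L^3$, multiplication by $e^{-iV_\infty\log t}$ has norm $O(\log t)$ on $H^1$ and on $H^{-1}$. By (\ref{profile}), the function $g=e^{-iV_\infty\log t}w$ thus satisfies
\[
\|g\|_{H^1}\lesssim\log^3t,\qquad\|\partial_tg\|_{H^{-1}}\lesssim t^{-10/9}.
\]
Interpolating on dyadic intervals, we see that $g$ has a limit $f$ in $L^2$. Then $|f|^2=\rho_\infty$, and (\ref{radiation}) follows.
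\end{proof}

\subsection{The fate of a kicked soliton}

Condition (\ref{H2}) enters through the next lemma, in which $\kappa$ and $N$ play no role.

\begin{lem}\label{kicked}
For every $T>0$ there is $\Lambda(\beta,T)$ such that $\Lambda_j\ge\Lambda(\beta,T)$ implies $\|J\phi_j(T)\|\le\|yq_j\|+1$.
\end{lem}

\begin{proof}
With $e_{jk}=v_{jk}/|v_{jk}|$, the kick (\ref{kick}) reads
\[
\Theta_j(y)=\sum_{k\ne j}\frac1{|v_{jk}|}\int_{\bR}\big(V[q_k](y+se_{jk})-V[q_k](se_{jk})\big)\,ds ,
\]
and Poisson's equation gives
\[
\Delta\Theta_j(y)=-4\pi\sum_{k\ne j}\frac1{|v_{jk}|}\int_{\bR}q_k^2(y+se_{jk})\,ds .
\]
All these terms have the same sign, so that the individual kicks cannot cancel. On any ball $|y|\le r$ we thus have
\[
\|\Theta_j\|_{C^3}\le C_r\Lambda_j,\qquad\Delta\Theta_j\le-c_r\Lambda_j,
\]
where $C_r,c_r>0$ depend only on $r$ and $\beta$.

\step The free wave $u=e^{it\Delta/2}(e^{i\Theta_j}q_j)$ satisfies
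\[
|u(t,x)|=(2\pi t)^{-3/2}\Big|\int e^{i\Theta_j(y)-ix\cdot y/t}\,e^{i|y|^2/2t}q_j(y)\,dy\Big| .
\]
The tail of this integral is uniformly small. We split the rest by a smooth partition of unity into small cubes, of a size independent of $\Lambda_j$. On each of them, $\partial_\mu^2\Theta_j\le-c_r\Lambda_j/6$ for some direction $\mu$. Van der Corput's lemma \cite[Ch.~VIII, \S1]{Ste} states that $|\int e^{i\Phi}g\,ds|\le C\lambda^{-1/2}\|g'\|_{L^1}$ whenever $g$ is compactly supported in an interval where $|\Phi''|\ge\lambda$. It bounds each piece by $O(\Lambda_j^{-1/2})$, uniformly in $x$.

So $\|u(t)\|_\infty\to0$ as $\Lambda_j\to\infty$, locally uniformly in $t>0$ and uniformly in the configuration. The same is true of the $L^{18/7}$ norm, by interpolation with $L^2$. By Strichartz's estimate, $u$ is bounded in $L^6_tL^{18/7}_x$, which takes care of small times. Hence $u\to0$ in $\mathcal Z=L^3([0,T];L^{18/7})$.

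\step The H\"older and Hardy-Littlewood-Sobolev inequalities give
\[
\|(K*(u_1u_2))u_3\|_{L^1_tL^2_x}\le C\|u_1\|_{\mathcal Z}\|u_2\|_{\mathcal Z}\|u_3\|_{\mathcal Z}.
\]
With Strichartz's estimate we get $\|\phi_j\|_{\mathcal Z}\le\|u\|_{\mathcal Z}+C_T\|\phi_j\|_{\mathcal Z}^3$, and likewise on each subinterval $[0,t]$. By continuity, $\|\phi_j\|_{\mathcal Z}\to0$. Next, use the identity
\[
J(V[\phi]\phi)=V[\phi]J\phi+\big(K*(\bar\phi J\phi-\phi\overline{J\phi})\big)\phi .
\]
It shows first that $\|J\phi_j\|_{\mathcal Z}$ is bounded, and then that $\|J\phi_j(T)\|\le\|yq_j\|+C\|\phi_j\|_{\mathcal Z}^2$, with $C=C(\beta,T)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

It remains to choose the constants in the right order.

\step Let $\Gamma_*=\Gamma_*(\beta)$ be an upper bound for $\|q_j\|+\|yq_j\|+1$. Put $T_*=C_0\Gamma_*^{C_0}$ and $\Lambda_*=\Lambda(\beta,T_*)$. By (\ref{H2}) and Lemma \ref{kicked}, the profile $w_j$ of $\phi_j$ satisfies $\|w_j(T_*)\|_{H^1}\le\Gamma_*$. Proposition \ref{criterion}, with $n=0$, bounds $\||w_j|^2\|_\ul$ for all $t\ge T_*$.

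\step Now fix $\kappa$. As $\phi_j(T_*)=\OS(1)$, Lemma \ref{linear} gives
\[
\|w_j(t)\|_X\le C_1(1+\log t)^4\qquad(t\ge T_*),
\]
with $C_1=C_1(\beta,\kappa)$. By (\ref{sums}), we may assume that $C_1\ge\sup_z\sum_j\la z-v_j\ra^{-1}$. Choose $T_1\ge T_*$ so large that $\Gamma=C_1(1+\log T_1)^4$ satisfies $T_1\ge C_0\Gamma^{C_0}$. This choice does not depend on $N$.

\step At last, take $N$ large, and let $\psi$ be the pure $N$-soliton of Proposition \ref{past}. By Proposition \ref{collision}, its profile satisfies
\begin{equation}
w(T_1)=w_0+\sum_je^{i\theta_j}w_j(T_1,\cdot-v_j),\qquad\|w_0\|_{H^1}\le1 .
\label{final}
\end{equation}
By Proposition \ref{criterion}, $\psi$ is pure radiation at $+\infty$. \qed

\section{Selection rules}\label{Rules}

We say that a solution \emph{condenses totally} if it is pure radiation at $-\infty$ and a pure multi-soliton at $+\infty$.

\begin{cor}\label{rule}
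Let $M>0$, $P\in\bR^3$ and $E\in\bR$. There is a totally condensing solution with these charges if and only if
\begin{equation}
\boxed{\ E>\frac{|P|^2}{2M}\,.\ }
\end{equation}
\end{cor}

\begin{cor}\label{velocities}
For every probability measure $\varrho$ on $\bR^3$, there is a sequence of normalized, totally condensing solutions whose incoming velocity distributions, and whose outgoing ones $\sum m_j\delta_{v_j}$, both converge weakly to $\varrho$.
\end{cor}

By time reversal it suffices to prove the corresponding statements for annihilation.

\step \emph{Admissible configurations.} Take $\beta=1$, $m_j=1$ and $b_j=0$. Let $C_n$ be a cubic grid of $n^3$ points, of mesh $1/n$, centred at the origin. Given points $\bar v_1,\dots,\bar v_k$ at mutual distances at least $3\delta$, put $N=kn^3$ and let the velocities run through
\[
N(\bar v_l+\delta C_n),\qquad l=1,\dots,k.
\]
Then (\ref{H1}) holds with $\kappa$ independent of $n$. Counting only the neighbours within one grid, we find, for $n\ge2$,
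\[
\Lambda_j\ge\frac{n^3-1}{\sqrt3\,N\delta}\ge\frac1{2k\delta}.
\]
So Theorem \ref{main} applies for $\delta\le1/(2k\Lambda_*)$ and $n$ large.

\step \emph{Proof of Corollary \ref{rule}.} For pure radiation, the potential energy tends to $0$. On profiles, $-i\nabla$ acts as $y-it^{-1}\nabla$, and $t^{-1}\|\nabla w\|\to0$. By Fatou's lemma,
\[
E-\frac{|P|^2}{2M}=\lim_{t\to\infty}\frac12\int\Big|y-\frac PM\Big|^2|w|^2\ge\frac12\int\Big|y-\frac PM\Big|^2|f|^2>0 .
\]
Conversely, using boosts and dilations, it is enough to reach $P=0$ and any prescribed value $e>0$ of $E/M^3$. Take $k=2$ and $\bar v_2=-\bar v_1$. By (\ref{charges}), $P=0$ and $E/M^3=\half|\bar v_1|^2+e_n$, where $e_n$ does not depend on $\bar v_1$, and $|e_n|\le\delta^2$ for large $n$. Choose $\delta$ small, then $n$ large, and $|\bar v_1|^2=2(e-e_n)$. \qed

\step \emph{Proof of Corollary \ref{velocities}.} Let $g$ be bounded and Lipschitz. In (\ref{final}), the $w_j(T_1)$ are $\OS(1)$ and have masses $m_j$. So, at $t=T_1$,
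\begin{equation}
\int g(y/N)|w|^2\,dy=\sum_jm_j\,g(v_j/N)+O(\sqrt N).
\label{distribution}
\end{equation}
For $t\ge T_1$, Lemma \ref{linear} gives $\|w(t)\|_{H^1}\lesssim\sqrt N(1+\log t)^2$. By (\ref{continuity}), the left-hand side of (\ref{distribution}) then varies by $O(1)$ only, so that (\ref{distribution}) holds with $f$ in place of $w$.

Apply this to the configurations above, and normalize by the dilation $\lambda=1/N$. Let $n\to\infty$, then $\delta\to0$. Both velocity distributions converge to $k^{-1}\sum_l\delta_{\bar v_l}$. Such measures, with distinct points $\bar v_l$, are weakly dense among probability measures, and a diagonal argument concludes. \qed

\section{Conclusion \& outlook}\label{Conclusion}

Under the SN evolution, the probability carried asymptotically by solitons can pass from exactly $0$ to exactly $1$, and conversely. Each soliton is stable, and each pairwise encounter is weak. The transition is produced by the collective kick (\ref{kick}), whose strength is measured by the dilation-invariant numbers (\ref{H2}).

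Let us state the limits of this result. We have not computed $\Lambda_*$ or $N_0$, and the method does not decide whether two or three solitons can annihilate. Condition (\ref{H2}) is only shown to be sufficient. For small $\Lambda_j$, Proposition \ref{collision} and orbital stability imply that the solitons survive over any fixed time when $N$ is large, but we have not followed them to $t=+\infty$.

Finally, annihilation holds on an open set of multi-solitons, whereas the incoming waves which condense totally are specially prepared. We make no claim about typical waves, for which partial condensation is expected on kinetic grounds \cite{LPT}.

\appendix
\section{Appendix}

\subsection{Sums over the velocities}

The $v_k$ are $a$-separated, with $a=\kappa N^{2/3}$. By comparing volumes, the $n$-th nearest of them to any point $z$ lies at a distance $\gtrsim an^{1/3}$ from it, for $n\ge2$. Let $\sum'$ denote a sum from which the nearest one is omitted. Uniformly in $z$,
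\begin{equation}
{\sum_k}'\frac1{|z-v_k|}\lesssim1,\qquad{\sum_k}'\frac1{|z-v_k|^2}\lesssim\frac1N,\qquad{\sum_k}'\frac1{|z-v_k|^3}\lesssim\frac{\log N}{N^2}.
\label{sums}
\end{equation}
Take $z=x/t$, and use also the trivial bound $N$ and the estimate $\sum_{n\ge1}\la atn^{1/3}\ra^{-4}\lesssim|at|^{-3}$. Uniformly in $x$,
\begin{equation}
{\sum_k}'\la x-v_kt\ra^{-s}\lesssim N\la Nt\ra^{-s}\quad(s=1,2),\qquad{\sum_k}'\la x-v_kt\ra^{-4}\lesssim N\la Nt\ra^{-3}.
\label{sumst}
\end{equation}
Since $\sup_p\sum_j\la p-v_j\ra^{-2}\lesssim1$, the Cauchy-Schwarz inequality in Fourier space gives
\begin{equation}
\Big\|\sum_j\cB_ju_j\Big\|^2\lesssim\sum_j\|u_j\|_{H^1}^2 .
\label{orth}
\end{equation}

\subsection{Two inequalities}

For a symmetric kernel $k\ge0$, the Cauchy-Schwarz inequality applied to $u(x)g(x')$ and $g(x)u(x')$ gives
\begin{equation}
\iint k(x,x')\,|gu|(x)\,|gu|(x')\le\|u\|^2\,\sup_x\int k(x,x')|g(x')|^2dx' .
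\label{Schur}
\end{equation}

Let $Z_0$ be the mean of a function $Z$ over the unit ball. For $r\ge1$, Poincar\'e's inequality gives $\int_{|y|\le r}|Z-Z_0|^2\lesssim r^5\int_{|y|\le r}|\nabla Z|^2$. Summing over dyadic $r$, we get
\begin{equation}
\int|Z-Z_0|^2\la y\ra^{-10}\lesssim\int|\nabla Z|^2\la y\ra^{-4}.
\label{Poincare}
\end{equation}

\end{document}
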